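\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\al}{\alpha}
\newcommand{\La}{\Lambda}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wlim}{\operatorname*{w-lim}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}

\begin{document}
\title{Admissible Representations of the Infinite\\ Spin Symmetric and Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the irreducible admissible spin representations of $S(\infty)\times S(\infty)$. They form the dual object in the problem of harmonic analysis for projective characters of the infinite symmetric group. We then solve the same problem for $U(\infty)\times U(\infty)$ and prove that, as Olshanski conjectured, Fock space constructions give all its irreducible admissible representations. In both cases a representation is specified by an extreme character, an irreducible representation of a compact group attached to this character, and a few partitions. In the spin case the partitions are strict, and there may be an extra sign.
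\end{abstract}

\section{Introduction}
In this paper we determine the admissible duals of two infinite-dimensional groups. For background on admissible representations see \cite{Ol89,Ol90,Ok}, and for their role in harmonic analysis see \cite{KOV,Ol03}.

\subsection{Admissible representations}
Let $\Gamma$ be $S(\infty)=\bigcup S(n)$ or $U(\infty)=\bigcup U(n)$. A unitary representation $T$ of $\Gamma\times\Gamma$ in a Hilbert space $\cH$ is a pair $(L,R)$ of commuting unitary representations of $\Gamma$. In the second case we assume that they are continuous on each $U(n)$. Set $D(g):=L(g)R(g)$.

A representation of $\Gamma$ is \emph{tame} if the vectors that are fixed, for some $n$, by the pointwise stabilizer of the first $n$ coordinates are dense. One calls $T$ \emph{admissible} if $D$ is tame. Extreme characters of $\Gamma$ correspond to those irreducible $T$ which have a $D$--fixed vector. These \emph{spherical} representations are only a small part of the admissible dual.

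A \emph{distribution} is a map $\La$ from $\R$ to partitions such that $\La(x)=\emptyset$ for all but finitely many $x$. We write $|\La|:=\sum_x|\La(x)|$, and $\ell(\lambda)$ denotes the number of parts of a partition $\lambda$.

\subsection{Projective characters}\label{ss:spin}
The spin symmetric group $\widetilde S$ is the double cover of $S(\infty)$ generated by a central involution $-1$ and by lifts $t_{ij}$ of the transpositions, with
\begin{equation*}
t_{ji}=-t_{ij},\qquad t_{ij}^2=1,\qquad t_{ij}t_{kl}t_{ij}=-t_{s(k)s(l)},\quad s=(ij).
\end{equation*}
A \emph{spin representation} of $S(\infty)\times S(\infty)$ is a pair $(L,R)$ of commuting unitary representations of $\widetilde S$ which both send $-1$ to $-1$. Then $D=LR$ descends to $S(\infty)$. It is never tame, because $L(t_{12})$ anticommutes with $D((n,n+1))$ for $n>2$. We therefore call $(L,R)$ \emph{admissible} if the vectors fixed, for some $n$, by $D(g)$ for all \emph{even} $g$ fixing $1,\dots,n$ are dense.

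Let $\Omega_+$ be the set of sequences $\omega=(\al_1\ge\al_2\ge\dots\ge0)$ with $\sum\al_i\le1$. For $x>0$ put $\nu(x):=\#\{i\colon\al_i=x\}$. By Nazarov's theorem \cite{Naz,Iv}, every normalized central positive definite function on $\widetilde S$ with $\chi(-g)=-\chi(g)$ is a mixture of extreme characters $\chi_\omega$, $\omega\in\Omega_+$. They are multiplicative on elements with disjoint supports, and for distinct indices
\begin{equation}\label{naz}
\chi_\omega(t_{jn_1}t_{jn_2}\cdots t_{jn_{2k}})=2^{-k}\textstyle\sum_i\al_i^{2k+1},\qquad k\ge1.
\end{equation}

Borodin \cite{Bor} found a distinguished family of non-extreme projective characters. Petrov \cite{Pet} described the corresponding random point $\omega$ by the determinantal process with the Macdonald kernel. That work concerns the spherical part of the dual. In \S\ref{s:spin} we find the whole dual (Theorem \ref{t:spin}). An irreducible admissible spin representation is given by a point $\omega$, an irreducible representation of the compact group $\prod_{x>0}U(\nu(x))$, and two strict partitions. These data obey one balance condition, and in some cases there is an extra sign.

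\subsection{The unitary group}
Set $\epsilon(x):=\operatorname{sgn}x(1-x)$. By the Edrei--Voiculescu theorem \cite{Ed,Vo,VK}, the extreme characters of $U(\infty)$ are exactly the normalized continuous central positive definite functions satisfying $\chi(g\oplus h)=\chi(g)\chi(h)$. They are given by $\chi(g)=\det\phi(g)$, where
\begin{equation}\label{phi}
\begin{split}
\phi(u)=u^k&e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\\
&\times\prod_{x<1/2}\big(1+x(u-1)\big)^{\epsilon(x)\nu(x)}\prod_{x\ge1/2}\big(x+(1-x)u^{-1}\big)^{\epsilon(x)\nu(x)}.
\end{split}
\end{equation}
Here $k\in\Z$, $\gamma^\pm\ge0$, and $\nu\colon\R\setminus\{0,1\}\to\Z_{\ge0}$ is a function for which the measure
\begin{equation}\label{m}
m:=\gamma^+\delta_0+\gamma^-\delta_1+\sum_x|x(1-x)|\,\nu(x)\,\delta_x
\end{equation}
is finite. In the customary notation, the points $x$ are the numbers $-\al_i^+$, $\beta_i^+$, $1-\beta_i^-$ and $1+\al_i^-$. Note that $m$ has compact support and that $\phi$ is holomorphic near the unit circle.

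In \S\ref{s:U} we classify the irreducible admissible representations of $U(\infty)\times U(\infty)$ (Theorem \ref{t:U}). They are given by a function $\phi$, an irreducible representation of $\prod_xU(\nu(x))$, and four arbitrary partitions.

\subsection{Comparison with other results}

\subsubsection{Linear representations of the symmetric group}
Olshanski \cite{Ol89} reduced the study of an admissible representation of $S(\infty)\times S(\infty)$ to a finite-dimensional \emph{root}, on which certain weak limits of transpositions act. Okounkov \cite{Ok} completed the classification, testing positivity on antisymmetrized vectors. We use both ideas in both sections, and \S\ref{s:spin} follows their scheme closely. The existence part of their theorem is used in \S\ref{ss:spinex}.

\subsubsection{Classical groups}
Olshanski \cite{Ol88,Ol90} constructed admissible representations of the infinite-dimensional classical pairs in Fock spaces, and conjectured that such constructions are exhaustive. His method of holomorphic extensions lets $U(\infty)$ act separately on the covariant and contravariant indices of a tame representation; we use this as well. Classification results for $GL(\infty)$ are due to Nessonov, see e.g.\ \cite{Nes}. As far as we know, the conjecture has remained open for $U(\infty)\times U(\infty)$, which is the group of the harmonic analysis in \cite{Ol03}.

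Our proof has two new steps. First, tensors of finite rank are shown to be analytic vectors (\S\ref{ss:an}). Second, an arbitrary irreducible admissible representation is shown to be a lowest weight module for a Lie algebra of infinite matrices over the algebra generated by two idempotents (\S\ref{ss:cur}). The coordinatization argument in that step is the one used for root graded Lie algebras \cite{BM}. The other classical pairs are not treated here.

\section{Spin representations}\label{s:spin}

\begin{theorem}\label{t:spin}
The irreducible admissible spin representations of $S(\infty)\times S(\infty)$ are classified by the triples $(\omega,\La^+,\La^-)$, where $\omega\in\Omega_+$ and $\La^\pm$ are distributions on $[0,1]$ such that $|\La^+|=|\La^-|$, the partitions $\La^\pm(0)$ are strict, and
\begin{equation}\label{spinineq}
\ell(\La^+(x))+\ell(\La^-(x))\le\nu(x)\qquad\text{for all }x>0.
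\end{equation}
A triple corresponds to one representation if $\ell(\La^+(0))+\ell(\La^-(0))$ is odd, and to two if it is even. These two differ by the twist $L\mapsto L\otimes\operatorname{sgn}$.
\end{theorem}

\begin{remark}
The Macdonald kernel process has no multiple points, so for the random $\omega$ of \cite{Pet} we have $\nu\le1$ almost surely. In this case (\ref{spinineq}) says that $\La^\pm$ put nonzero integer charges on finitely many particles $\al_i$. The total charge must be $|\La^-(0)|-|\La^+(0)|$.
\end{remark}

\subsection{Grading and limit operators}
Let $T=(L,R)$ be an admissible spin representation. Write $L_{ij}:=L(t_{ij})$ and $R_{ij}:=R(t_{ij})$. By admissibility, $D((n,n+1))$ converges strongly to a unitary involution $J$, which anticommutes with all $L_{ij}$ and $R_{ij}$. Let $|g|$ be the parity of $g$. Then $U(g):=D(g)J^{|g|}$ is a tame representation of $S(\infty)$, and
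\begin{equation*}
U(g)L_{ij}U(g)^{-1}=L_{g(i)g(j)},\quad U(g)R_{ij}U(g)^{-1}=R_{g(i)g(j)},\quad L_{ij}R_{ij}=U((ij))J.
\end{equation*}

By Lieberman's theorem \cite{Lie}, $U$ is a direct sum of subrepresentations of tensor powers of $\ell^2$. Hence $p_j:=\wlim_nU((jn))$ is the projection onto the tensors that do not contain the index $j$. These projections commute, and $p_jU((ij))p_j=p_ip_j$. For a finite set $I$ put $P_I:=\prod_{j\notin I}p_j$.

The self-adjoint operators
\begin{equation*}
a_i:=\sqrt2\,\wlim_nL_{in},\qquad b_i:=\sqrt2\,\wlim_nR_{in},\qquad c_k:=\wlim_na_n^k
\end{equation*}
exist, because the matrix elements between vectors in the range of any $P_I$ stabilize. Passing to the limit in the relations of $\widetilde S$ gives
\begin{equation}\label{rel1}
Ja_i=-a_iJ,\qquad L_{kl}a_iL_{kl}=-a_{s(i)}\ \ (s=(kl)),\qquad a_ia_j=-a_ja_i\ \ (i\ne j).
\end{equation}
The operators $L_{ij},a_i$ commute with $R_{kl},b_k$. Each of them commutes with $p_j$ unless it carries the index $j$.

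If $\xi$ is in the range of $P_I$ and $j\notin I$, then $U((jn))\xi=\xi$ for large $n$. So next to $p_j$ we may replace the index $j$ by $n\to\infty$, which gives
\begin{equation}\label{rel2}
p_jL_{ij}p_j=a_ip_j/\sqrt2,\qquad p_ja_j^kp_j=c_kp_j,\qquad b_jp_j=a_jJp_j.
\end{equation}
Relations (\ref{rel1}) and (\ref{rel2}) also hold with $(L,a)$ and $(R,b)$ interchanged. The last one implies $a_j^kp_j=\pm b_j^kJ^kp_j$, with the plus sign for even $k$.

We say that $T$ \emph{has character $\omega$} if $c_{2k-1}=0$ and $c_{2k}=\sum_i\al_i^{2k+1}$ for all $k\ge1$.

\begin{lemma}
If $T$ is irreducible, then it has a character $\omega\in\Omega_+$.
\end{lemma}
\begin{proof}
For odd $k$ the operator $c_k$ anticommutes with all $L_{ij}$. Hence it anticommutes with $a_n^k$, and so with itself. Being self-adjoint, it vanishes. For even $k$ it commutes with $T$ and is a scalar.

Take a unit eigenvector $\xi$ of $J$ in the range of some $P_I$. On the copy of $\widetilde S$ that fixes $I$ pointwise, the function $\langle L(g)\xi,\xi\rangle$ is central, because $D(g)\xi=\pm\xi$ there. So it is a mixture of the $\chi_\omega$. By (\ref{rel2}), its value on the element in (\ref{naz}) is $2^{-k}c_{2k}$, and its value on a product of two disjoint such elements is the square of this number. Thus $\sum_i\al_i^{2k+1}$ has mean $c_{2k}$ and variance zero under the mixing measure.
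\end{proof}

\subsection{The root}
Let $T$ have character $\omega$. Its \emph{depth} $d$ is the least size of a set $I$ with $P_I\ne0$. Put $P:=P_{\{1,\dots,d\}}$. The \emph{root} of $T$ is the space $P\cH$ together with the \emph{root operators} $J,L_{ij},R_{ij},a_i,b_i$, where $i,j\le d$. By minimality, $p_iP=0$ for $i\le d$.

\begin{lemma}\label{l:red}
For $g,h\in\widetilde S$, the restriction of $PL(g)R(h)P$ to $P\cH$ is a polynomial in the root operators. This polynomial depends only on $g,h,d$ and $\omega$.
\end{lemma}
\begin{proof}
We have $L(g)R(h)=L(gh^{-1})J^{|h|}U(h)$. Let $I=\{1,\dots,d\}$. It suffices to bring $P_I\,\mu\,P_{I'}$ to the form $Q\,U(w)P_{I'}$, where $|I'|=d$, $\mu$ is a monomial in the $L_{ij}$ and $a_i$, $Q$ is a polynomial in the root operators, and $wI'=I$. Indeed, if a permutation $w'$ preserves $I$, then $U(w')$ acts on $P\cH$ as a product of operators $L_{ij}R_{ij}J$ with $i,j\le d$.

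For any index $j$, relations (\ref{rel1}) allow us to write
\begin{equation*}
\mu=\pm\mu'a_j^k\qquad\text{or}\qquad\mu=\pm L_{jl}\,\mu'a_j^k=\pm a_l^kL_{jl}\,\mu',
\end{equation*}
where $\mu'$ does not contain $j$ and no new indices appear. If $j\notin I\cup I'$, we may replace $\mu$ by $p_j\mu p_j$. By (\ref{rel2}) this is $\pm c_k\mu'p_j$ or $\pm2^{-1/2}a_l^{k+1}\mu'p_j$. So we can assume that all indices of $\mu$ lie in $I\cup I'$. This settles the case $I=I'$.

Otherwise take $j\in I\setminus I'$. Replace $a_j^kP_{I'}$ by $\pm b_j^kJ^kP_{I'}$ and move the root operator $b_j^kJ^k$ to the left. We are left with $\mu=\mu'$ or $\mu=L_{jl}\mu'$. In the first case, and in the second if $l\in I$, the result is zero, since $\mu'$ commutes with $p_j$ and $P_Ip_j=0$.

Let $l\in I'\setminus I$. Put $I'':=(jl)I'$ and $\mu'':=U((jl))\mu'U((jl))$. The monomial $\mu''$ does not contain $l$, and $l\notin I\cup I''$. Using $L_{jl}=R_{jl}U((jl))J$ and then (\ref{rel2}), we get
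\begin{equation*}
P_IL_{jl}\mu'P_{I'}=\pm JP_IR_{jl}\mu''P_{I''}U((jl))=\pm2^{-1/2}Jb_j\,P_I\mu''P_{I''}U((jl)).
\end{equation*}
Since $|I\setminus I''|<|I\setminus I'|$, induction finishes the proof.
\end{proof}

\begin{proposition}\label{p:spinroot}
Every irreducible subspace of the root generates an irreducible subrepresentation, which has this subspace as its root. If $T$ is irreducible, then its root is irreducible, and $T$ is determined by $\omega$ and the root.
\end{proposition}
\begin{proof}
Let $F\subset P\cH$ be a closed subspace invariant under the root operators, and let $[F]$ be its cyclic span. Lemma \ref{l:red} gives $P[F]=F$. The projection $P$ and the root operators lie in the von Neumann algebra generated by $T$. Therefore restriction embeds the commutant of $T$ in $[F]$ into the commutant of the root operators in $F$. This proves both irreducibility statements. Finally, a representation is determined by its matrix coefficients on a cyclic subspace.
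\end{proof}

\subsection{Irreducible roots}
In an irreducible root, symmetric polynomials in the $a_i^2$, and those in the $b_i^2$, are central and hence scalar. So the root is induced from a joint eigenspace $F$ of all $|a_i|$ and $|b_i|$. This space is irreducible under $J$, the $a_i,b_i$, and those $L_{ij},R_{ij}$ which preserve it.

Consider the block of $n$ indices with $|a_i|=x$ on $F$. If $x>0$, the operators $a_i/x$ generate a Clifford algebra $\Cl_n$. By (\ref{rel1}), the operators
\begin{equation}\label{sigma}
\sigma_{ij}:=L_{ij}(a_i-a_j)/(\sqrt2\,x)
\end{equation}
commute with this algebra and satisfy the relations of the transpositions in $S(n)$. So the block contributes the superalgebra $\C[S(n)]\otimes\Cl_n$. Its simple summands are labelled by the partitions of $n$, and they are of type $Q$ exactly when $n$ is odd.

If $x=0$, the block contributes the twisted group algebra of $S(n)$. By Schur's theorem, its simple summands as a superalgebra are labelled by the strict partitions $\lambda$ of $n$, and they are of type $Q$ exactly when $n-\ell(\lambda)$ is odd \cite{Kl}.

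In this way $L$ gives a distribution $\La^+$ and $R$ gives a distribution $\La^-$, with $|\La^\pm|=d$. Replace each generator $y$ of the form $R_{ij}$ or $b_i$ by $\sqrt{-1}\,yJ$. Then $F$, graded by $J$, is an irreducible module over the graded tensor product of the simple superalgebras just listed. The number of factors of type $Q$ has the parity of $\ell(\La^+(0))+\ell(\La^-(0))$. If it is odd, the module is unique. If it is even, there are two modules, which differ by the change of grading. The twist of $L$ by $\operatorname{sgn}$ changes the signs of $J$ and of all odd generators, so it interchanges the two.

\subsection{Necessity of (\ref{spinineq})}
Fix $x>0$ and put $r^\pm:=\ell(\La^\pm(x))$. Let $e_i$ and $e_i'$ be the spectral projections of $|a_i|$ and $|b_i|$ at $x$. Let $\sigma'_{ij}$ be the analogue of (\ref{sigma}) for $R$. There are sets $I^\pm\subset\{1,\dots,d\}$ of sizes $r^\pm$ and a unit vector $\xi\in P\cH$ such that
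\begin{equation*}
e_i\xi=\xi,\quad\sigma_{ii'}\xi=-\xi\quad(i,i'\in I^+),\qquad e'_k\xi=\xi,\quad\sigma'_{kk'}\xi=-\xi\quad(k,k'\in I^-).
\end{equation*}
Put $n:=d+1$ and $\eta:=e_n\xi$. By (\ref{rel2}) we also have $\eta=e_n'\xi$. The antisymmetrizers over $I^+\cup\{n\}$ and $I^-\cup\{n\}$ are commuting projections, and $\eta$ is already antisymmetric in $I^+$ and in $I^-$. Hence
\begin{equation}\label{pos1}
\Big\langle\Big(1-\sum_{i\in I^+}\sigma_{in}\Big)\Big(1-\sum_{k\in I^-}\sigma'_{kn}\Big)\eta,\eta\Big\rangle\ge0.
\end{equation}

We compute the terms. By (\ref{rel2}), the spectral measure of $|a_n|$ in the state $\xi$ is $\sum_i\al_i\delta_{\al_i}+(1-\sum_i\al_i)\delta_0$. So $\|\eta\|^2=x\nu(x)$. Next, (\ref{rel1}) gives
\begin{equation*}
\sigma_{in}e_ie_n=e_i(L_{in}a_i+a_iL_{in})e_i/(\sqrt2\,x).
\end{equation*}
By (\ref{rel2}) we get $\langle\sigma_{in}\eta,\eta\rangle=\langle a_i^2\xi,\xi\rangle/x=x$, and the same holds for $\sigma'_{kn}$.

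The term $\langle\sigma_{in}\sigma'_{kn}\eta,\eta\rangle$ is a sum of expressions $\langle L_{in}R_{kn}\xi_1,\xi_2\rangle$ with $\xi_1,\xi_2\in P\cH$. Since $R_{kn}=-R_{ik}R_{in}R_{ik}$ for $k\ne i$, we may assume $k=i$. The expression is then $\langle U((in))J\xi_1,\xi_2\rangle=\langle p_iJ\xi_1,\xi_2\rangle=0$.

Thus (\ref{pos1}) reads $x(\nu(x)-r^+-r^-)\ge0$.

\subsection{Existence}\label{ss:spinex}
We use the following part of the linear theory \cite{Ol89,Ok}. Let $\omega\in\Omega_+$, and let $\La^\pm$ be distributions on $[0,1]$ with $|\La^\pm|=d$ satisfying (\ref{spinineq}); the values $\La^\pm(0)$ may be any partitions. Then there is an admissible linear representation $(L^\circ,R^\circ)$ of depth $d$ with these two properties:
\begin{itemize}
\item the operators $A_i:=\wlim_nL^\circ((in))$ satisfy $\wlim_nA_n^k=\sum_i\al_i^{k+1}$ for $k\ge1$;
\item the root is $W_+\otimes W_-$, where $W_+$ is the irreducible module over $S(d)\ltimes\C[A_1,\dots,A_d]$ in which the block $A_i=x$ carries the partition $\La^+(x)$, and $W_-$ is the analogous module for $R^\circ$ and $\La^-$.
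\end{itemize}

Let $\Cl_\infty$ be the Clifford algebra with self-adjoint generators $\theta_i$, $\theta_i^2=1$, completed to a Hilbert space by means of its trace. Let $t_{ij}$ act on it by left and by right multiplication by $(\theta_i-\theta_j)/\sqrt2$. This is an admissible spin representation in which $J$ is the parity and $U$ permutes the $\theta_i$.

In its tensor product with $(L^\circ,R^\circ)$ we have $a_i=A_i\otimes\theta_i$. So the product has character $\omega$, depth $d$ and root $W_+\otimes W_-\otimes\Cl_d$. For $x>0$ we get $\sigma_{ij}=L^\circ((ij))$, and similarly for $R$. So the partitions $\La^\pm(x)$, $x>0$, are unchanged.

At $x=0$, the tensor product of the regular representation of $S(n)$ with a spin representation is a multiple of the regular spin representation. Hence any prescribed strict partition occurs for a suitable choice of the ordinary partition at $0$. The projections onto the prescribed left and right labels are then nonzero elements of $\operatorname{End}W_\pm\otimes\Cl_d^{\rm even}$. Their product is nonzero, because $\Cl_d^{\rm even}\otimes\Cl_d^{\rm even}$ acts faithfully on $\Cl_d$ by left and right multiplications.

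Proposition \ref{p:spinroot} now gives an irreducible representation with the required triple. The twist by $\operatorname{sgn}$ gives the second one when there are two. Theorem \ref{t:spin} is proved.

\section{The unitary group}\label{s:U}

\begin{theorem}\label{t:U}
The irreducible admissible representations of $U(\infty)\times U(\infty)$ are in one-to-one correspondence with the triples $(\phi,\La^+,\La^-)$, where $\phi$ is a function {\rm(\ref{phi})} and $\La^\pm$ are distributions on $\R$ such that
\begin{equation}\label{Uineq}
\begin{aligned}
\ell(\La^+(x))+\ell(\La^-(x))&\le\nu(x)&&\text{for }x\notin[0,1],\\
\La^+(x)_1+\La^-(x)_1&\le\nu(x)&&\text{for }0<x<1.
\end{aligned}
\end{equation}
Here $\lambda_1$ is the largest part of $\lambda$. There are no conditions at $x=0,1$. Every such representation is contained in a tensor product of a spherical representation, finitely many Fock representations, and a pair of tame representations of the two factors.
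\end{theorem}

\subsection{Particles and the character}
Let $V=\ell^2$, and let $T=(L,R)$ be admissible. By the theorem of Kirillov and Olshanski \cite{Ki,Ol90}, every tame representation of $U(\infty)$ is a direct sum of tensor representations $S_\lambda V\otimes S_\mu\overline V$, and these are irreducible and pairwise inequivalent. Applied to $D$, this gives
\begin{equation*}
\cH=\bigoplus_{p,q\ge0}\cH_{p,q},\qquad
\cH_{p,q}=\big(V^{\otimes p}\otimes\overline V^{\otimes q}\otimes\cM_{p,q}\big)^{S(p)\times S(q)},
\end{equation*}
where $\cM_{p,q}$ is a unitary representation of $S(p)\times S(q)$.

We view the $p+q$ indices of a tensor as the sites occupied by $p$ particles and $q$ antiparticles. Let $\cD$ be the space of vectors with finitely many nonzero components in the $\cH_{p,q}$ and finitely many occupied sites. Let $A_{ij}$ and $B_{ij}$ be the two actions of the matrix unit $e_{ij}$ on $\cD$ which move a particle, respectively an antiparticle, from $j$ to $i$. The operators $A_{ii},B_{ii}$ are the occupation numbers, and $D_{ij}:=dD(e_{ij})=A_{ij}-B_{ji}$. An index is called \emph{fresh} if it differs from all indices and occupied sites under discussion.

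Suppose that $g$ acts only on the coordinates in a finite set $I$. Then $L(g)$ commutes with the restriction of $D$ to the unitary group of the other coordinates. Applying the Kirillov--Olshanski theorem to that group, we see that
\begin{equation}\label{loc}
L(g)\text{ commutes with }A_{kl}\text{ and }B_{kl}\text{ for }k,l\notin I.
\end{equation}

We call $T$ \emph{homogeneous} if $p-q$ is the same for all nonzero $\cH_{p,q}$ and there is a function $\phi$ of the form (\ref{phi}) such that
\begin{equation}\label{char}
\langle L(g)\xi,\eta\rangle=\det\phi(g)\,\langle\xi,\eta\rangle
\end{equation}
whenever $g$ acts only on sites which are empty in both $\xi$ and $\eta$.

Every irreducible $T$ is homogeneous. Indeed, for $|u|=1$ the operator equal to $u^{p-q}$ on $\cH_{p,q}$ is the strong limit of $D(u1_N)$, so it commutes with $T$. Further, shift $g$ to more and more distant coordinates. The operators $L(g)$ then converge weakly, and the limit commutes with $T$. So it is a scalar $\chi(g)$. The function $\chi$ is continuous, central, positive definite and multiplicative, hence $\chi(g)=\det\phi(g)$.

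Until \S\ref{ss:Uex} we assume that $T$ is homogeneous.

\subsection{Analytic vectors}\label{ss:an}

\begin{lemma}\label{l:an}
Every vector of $\cD$ is analytic for the restriction of $L$ to every $U(N)$. The operators $E_{ij}:=dL(e_{ij})$ preserve $\cD$.
\end{lemma}
\begin{proof}
Let $\xi\in\cD\cap\cH_{p,q}$ and $r:=p+q+1$. Take $N\ge2r$ so large that $\xi$ occupies only sites up to $N$. Then $\xi$ lies in a finite-dimensional subspace $W\subset\cH_{p,q}$ which is invariant under $D(U(N))$ and has an orthonormal basis of vectors $\zeta$ with definite occupation numbers.

The function $\sum_\zeta\langle L(g)\zeta,\zeta\rangle$ on $U(N)$ is central and positive definite. So it equals $\sum_\lambda n_\lambda\chi^\lambda(g)$, where $n_\lambda\ge0$ and $\chi^\lambda$ are the irreducible characters. Let $w(\kappa)$, $\kappa\in\Z^N$, be its Fourier coefficients on the diagonal torus. Then $n_\lambda\le w(\lambda)$. Moreover, by $\mathfrak{sl}_2$--theory, $w$ does not decrease when two coordinates $\kappa_i>\kappa_j$ are replaced by $\kappa_i-1$ and $\kappa_j+1$.

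Let $K=\max_i|\kappa_i|$. We claim that such moves take $\kappa$ to a weight $\kappa'$ having $r$ coordinates of modulus at least $K/(2r)-1$. If $\kappa$ has $r$ coordinates of modulus at least $K/(2r)$, there is nothing to do. Otherwise, equalize the extreme coordinate with $r-1$ coordinates of modulus less than $K/(2r)$. The sum of these $r$ coordinates has modulus at least $K/2$, which proves the claim.

Each $\zeta$ occupies fewer than $r$ sites, so one of these $r$ sites, say $i$, is empty in $\zeta$. By (\ref{char}), the contribution of $\zeta$ to $w(\kappa')$ is at most the Fourier coefficient $\widehat\phi(\kappa'_i)$. Since $\phi$ is holomorphic near the unit circle, $w(\kappa)\le w(\kappa')\le Ce^{-cK}$ for some $C,c>0$.

The $\lambda$--isotypic component of $\xi$ under $L$ has squared norm at most $n_\lambda\chi^\lambda(1)\|\xi\|^2$. This decays exponentially in $\max_i|\lambda_i|$, so $\xi$ is analytic.

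By (\ref{loc}), $E_{ij}\xi$ occupies finitely many sites. The closed span of all vectors $E_{kl}\zeta$, $\zeta\in\cD\cap\cH_{p,q}$, is $D$--invariant. It is spanned by $D$--weight vectors whose weights have $\ell^1$--norm at most $p+q+2$. But $S_\lambda V\otimes S_\mu\overline V$ has a weight of norm $|\lambda|+|\mu|$. Hence $E_{ij}\xi$ has components only in the spaces $\cH_{p',q'}$ with $p'+q'\le p+q+2$.
\end{proof}

\subsection{The algebra of two idempotents}\label{ss:cur}
Let $\cP$ be the unital $*$--algebra freely generated by two self-adjoint idempotents $e$ and $\pi$. Put
\begin{equation*}
f:=1-e,\qquad z:=(e-\pi)^2,\qquad v:=e\pi f.
\end{equation*}
The element $z$ is central, and
\begin{equation*}
\pi=(1-z)e+zf+v+v^*,\qquad vv^*=z(1-z)e,\qquad v^*v=z(1-z)f.
\end{equation*}
The spaces $e\cP e$, $f\cP f$, $e\cP f$, $f\cP e$ are $\C[z]e$, $\C[z]f$, $\C[z]v$, $\C[z]v^*$. We give them the degrees $0,0,1,-1$.

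\begin{proposition}
There are operators $X_{ij}(a)$ on $\cD$, defined for $i\ne j$ and linear in $a\in\cP$, such that $X_{ij}(1)=D_{ij}$, $X_{ij}(e)=A_{ij}$, $X_{ij}(\pi)=E_{ij}$, and
\begin{equation}\label{St}
\begin{aligned}
{}[X_{ij}(a),X_{jk}(b)]&=X_{ik}(ab)&&(i\ne k),\\
[X_{ij}(a),X_{kl}(b)]&=0&&(j\ne k,\ l\ne i).
\end{aligned}
\end{equation}
The formal adjoint of $X_{ij}(a)$ is $X_{ji}(a^*)$. Conjugation by $D(w)$, for a permutation matrix $w$, permutes the indices.
\end{proposition}
\begin{proof}
Consider families $X=(X_{ij})_{i\ne j}$ of operators on $\cD$. Call $X$ \emph{covariant} if $[D_{ik},X_{kj}]=[X_{ik},D_{kj}]=X_{ij}$ for distinct $i,j,k$. Call $X$ and $Y$ \emph{compatible} if $[X_{ij},Y_{kl}]=0$ whenever $j\ne k$ and $l\ne i$.

The families $D,A,E$ are covariant, and any two of them, equal or not, are compatible. Only the pair $E,A$ needs an argument. For disjoint indices we use (\ref{loc}). The case $k=i$, $l\ne j$ follows from $A_{il}=[D_{in},A_{nl}]$ with $n$ fresh. The case $l=j$ then follows from $A_{kj}=[A_{kn},D_{nj}]$.

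Given a set of covariant and mutually compatible families containing $D$, define for two of its members $(XY)_{ij}:=[X_{ik},Y_{kj}]$, $k\ne i,j$. This does not depend on $k$: for fresh $l$ the Jacobi identity gives
\begin{equation*}
[X_{ik},Y_{kj}]=[[X_{il},D_{lk}],Y_{kj}]=[X_{il},[D_{lk},Y_{kj}]]=[X_{il},Y_{lj}].
\end{equation*}
Taking $k$ fresh, we see that $XY$ is covariant, and that it is compatible with every family compatible with $X$ and $Y$. So $XY$ may be added to the set. The product is associative, because $[[X_{ik},Y_{kl}],Z_{lj}]=[X_{ik},[Y_{kl},Z_{lj}]]$ for distinct indices.

Thus $A$ and $E$ generate an associative algebra with unit $D$, in which $AA=A$ and $EE=E$. This gives a homomorphism from $\cP$. The last two assertions hold for the generators and pass to products.
\end{proof}

Put $Y_{ij}(a,b):=[X_{ij}(a),X_{ji}(b)]$. Relations (\ref{St}) and the Jacobi identity imply
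\begin{align}
[Y_{ij}(a,b),X_{kl}(c)]&=X_{kl}(\delta_{ki}\,abc-\delta_{kj}\,bac-\delta_{li}\,cab+\delta_{lj}\,cba),\label{Y1}\\
Y_{ij}(ab,c)&=Y_{ik}(a,bc)+Y_{kj}(b,ca)\qquad(k\ne i,j).\label{Y2}
\end{align}
To check (\ref{Y1}) when $\{k,l\}=\{i,j\}$, write $X_{kl}(c)=[X_{kn}(c),X_{nl}(1)]$ with $n$ fresh.

By (\ref{loc}) and induction on the length of a word in $e,\pi$, the occupation numbers at a site $k\ne i,j$ commute with $X_{ij}(a)$. Also $A_{ii}-A_{kk}=Y_{ik}(e,1)$ and $B_{kk}-B_{ii}=Y_{ik}(f,1)$. So (\ref{Y1}) shows how $X_{ij}(a)$ changes the occupation numbers at $i$ and $j$. For $h\in\C[z]$:
\begin{itemize}
\item $X_{ij}(he)$ moves a particle from $j$ to $i$;
\item $X_{ij}(hf)$ moves an antiparticle from $i$ to $j$;
\item $X_{ij}(hv)$ creates a particle at $i$ and an antiparticle at $j$;
\item $X_{ij}(hv^*)$ removes an antiparticle from $i$ and a particle from $j$.
\end{itemize}
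In particular, such an operator kills any vector in which there is nothing to move or remove.

\begin{lemma}\label{l:bubble}
Let the sites $k,l$ be empty in $\xi\in\cD$. Then for all $h_1,h_2\in\C[z]$,
\begin{equation*}
Y_{kl}(h_1v^*,h_2v)\,\xi=\Big(\int h_1h_2\,dm\Big)\xi,
\end{equation*}
where $m$ is the measure {\rm(\ref{m})}.
\end{lemma}
\begin{proof}
By (\ref{Y2}), for fresh $l'$ the operator equals $Y_{kl'}(v^*,h_1h_2v)+Y_{l'l}(h_1e,h_2vv^*)$. The second term kills $\xi$. So we may assume that $h_1=1$ and $h_2=(1-z)^{n-2}$ with $n\ge2$. The operator preserves all occupation numbers, so it suffices to pair the result with vectors $\eta\in\cD$ in which $k$ and $l$ are empty.

Put $k_1=k$, $k_2=l$, and let $k_3,\dots,k_n$ be fresh. In the expression
\begin{equation}\label{cyc}
\langle E_{k_1k_2}E_{k_2k_3}\cdots E_{k_nk_1}\xi,\eta\rangle
\end{equation}
substitute $\pi=(1-z)e+zf+v+v^*$. The rightmost factor must create a pair. Each intermediate factor must move the particle on, since its second site has to end up empty. The leftmost factor must remove the pair. By (\ref{St}), the expression (\ref{cyc}) therefore equals $\langle Y_{kl}(v^*,(1-z)^{n-2}v)\xi,\eta\rangle$.

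On the other hand, by (\ref{char}), it equals $\langle\xi,\eta\rangle$ times the coefficient of $\tau:=t_1\cdots t_n$ in $\det\phi(g)$, where
\begin{equation*}
g=(1+t_1e_{12})(1+t_2e_{23})\cdots(1+t_ne_{n1}).
\end{equation*}
The product of the first $n-1$ factors is $(1-\sum_{i<n}t_ie_{i,i+1})^{-1}$, and the last factor is a rank one perturbation of $1$. This gives
\begin{equation*}
\det(1+x(g-1))=1+x(1-x)^{n-1}\tau.
\end{equation*}
Moreover $\det g=1$, $\tr(g-1)=\tau$, and $\tr(g^{-1}-1)=\delta_{n2}\tau$. By (\ref{phi}) the coefficient of $\tau$ is $\int(1-x)^{n-2}\,m(dx)$.
\end{proof}

\subsection{The root}
Let $\cH_{p,q}$ be the nonzero component with the least $p$. Put $\cM:=\cM_{p,q}$ and $\cD_0:=\cD\cap\cH_{p,q}$. For sequences of sites $\bi=(i_1,\dots,i_p)$ and $\bj=(j_1,\dots,j_q)$, define $\iota(\bi,\bj)\colon\cM\to\cD_0$ by
\begin{equation*}
\iota(\bi,\bj)\mu:=(p!\,q!)^{-1/2}\sum_{w\in S(p)\times S(q)}w\,(e_{i_1}\otimes\dots\otimes e_{i_p}\otimes\bar e_{j_1}\otimes\dots\otimes\bar e_{j_q}\otimes\mu).
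\end{equation*}
The images of these maps span $\cD_0$. If all the sites are distinct, $\iota(\bi,\bj)$ is an isometry onto the subspace with the corresponding occupation numbers. Write $\bi[s\to k]$ for $\bi$ with $i_s$ replaced by $k$.

\begin{lemma}\label{l:dots}
There are commuting bounded self-adjoint operators $x_1,\dots,x_p$, $y_1,\dots,y_q$ on $\cM$, permuted by $S(p)\times S(q)$, such that for all $\bi,\bj$ and $h\in\C[z]$,
\begin{align*}
X_{kl}(he)\,\iota(\bi,\bj)&=\sum_{s\colon i_s=l}\iota(\bi[s\to k],\bj)\,h(x_s),\\
X_{kl}(hf)\,\iota(\bi,\bj)&=-\sum_{t\colon j_t=k}\iota(\bi,\bj[t\to l])\,h(y_t).
\end{align*}
\end{lemma}
\begin{proof}
First let the sites be distinct, $l=i_s$, and $k$ fresh. The occupation numbers show that the first formula with $h=z$ holds for a unique operator $x_s$. By covariance under permutations, $x_s$ does not depend on the sites, and the $x_s$ are permuted as stated. Since $ze$ is self-adjoint, $x_s$ is symmetric. It is defined on all of $\cM$, so it is bounded.

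Define $y_t$ in the same way. The second relation in (\ref{St}) shows that all these operators commute. The first relation, with a fresh middle index, gives the formulas for all $h$.

For arbitrary $\bi,\bj$, choose distinct fresh sites $\bi',\bj'$ and write
\begin{equation*}
\iota(\bi,\bj)=\prod_sA_{i_si'_s}\prod_tB_{j_tj'_t}\;\iota(\bi',\bj').
\end{equation*}
By (\ref{St}), $X_{kl}(he)$ commutes with the factors $B_{j_tj_t'}=-X_{j_t'j_t}(f)$. Its commutator with $A_{i_si'_s}$ is $\delta_{li_s}X_{ki'_s}(he)$, and it kills $\iota(\bi',\bj')$. This gives the first formula. The second is obtained in the same way.
\end{proof}

The \emph{root} of $T$ is the space $\cM$ with the action of $S(p)\times S(q)$ and the operators $x_s,y_t$. In an irreducible root, symmetric polynomials in the $x_s$, and those in the $y_t$, are scalars. So the root is induced from a joint eigenspace. It is therefore labelled by two distributions $\La^+,\La^-$ with $|\La^+|=p$ and $|\La^-|=q$. Here $\La^+(x)$ describes the action of the permutations of $\{s\colon x_s=x\}$ on that eigenspace, and $\La^-(x)$ does the same for the $y_t$.

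\begin{proposition}\label{p:Uroot}
Every irreducible subspace of the root generates an irreducible subrepresentation, which has this subspace as its root. If $T$ is irreducible, then its root is irreducible, and $T$ is determined by $\phi$ and the root.
\end{proposition}
\begin{proof}
Let $\mathfrak g$ be the abstract Lie algebra with generators $X_{ij}(a)$, linear in $a$, and relations (\ref{St}). By (\ref{Y1}) it is spanned by the $X_{ij}(a)$ and the $Y_{ij}(a,b)$. It is graded by the degree in $\cP$, and an element of degree $n$ adds $n$ to the number of particles. So elements of negative degree kill $\cD_0$, and elements of positive degree map $\cD$ into the orthogonal complement of $\cD_0$.

By the Poincar\'e--Birkhoff--Witt theorem, for each $Z\in U(\mathfrak g)$ there is $Z_0\in U(\mathfrak g_0)$, independent of $T$, such that $\langle Z\xi,\eta\rangle=\langle Z_0\xi,\eta\rangle$ for all $\xi,\eta\in\cD_0$. Here $\mathfrak g_0$ is the part of degree zero. It is spanned by the elements in Lemma \ref{l:dots}, their commutators, and the elements $Y_{ij}(a,c)$ with $a\in f\cP e$, $c\in e\cP f$. For the latter, two applications of (\ref{Y2}) with fresh $k,l$ give
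\begin{equation*}
Y_{ij}(a,c)=Y_{ik}(f,ac)+Y_{lj}(e,ca)+Y_{kl}(a,c).
\end{equation*}
The first two terms are known from Lemma \ref{l:dots}, and the last from Lemma \ref{l:bubble}. Hence all numbers $\langle Z\xi,\eta\rangle$ are given by universal formulas in terms of $\phi$ and the root.

The off-diagonal matrix units generate $\mathfrak{sl}_N$. So we know the Taylor series at the identity of the function $\langle L(g)\xi,\eta\rangle$ on $SU(N)$. By Lemma \ref{l:an} this determines the function. For $g\in U(N)$, let $g'$ act by $u=\det g^{-1}$ at a fresh site. By (\ref{char}),
\begin{equation*}
\langle L(g'g)\xi,\eta\rangle=\phi(u)\langle L(g)\xi,\eta\rangle.
\end{equation*}
Since $\det g'g=1$ and $\phi(u)\ne0$ for $u\ne-1$, the function is determined on $U(N)$ by continuity. The space $\cD_0$ is $D$--invariant, so all matrix coefficients of $T$ on $\cD_0$ are determined by $\phi$ and the root.

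The same formulas show that orthogonal invariant subspaces of the root generate orthogonal subrepresentations. So the subrepresentation generated by an invariant subspace $F\subset\cM$ has root $F$. An operator commuting with this subrepresentation preserves $\cD$ and commutes with the $D_{ij}$, $A_{ij}$ and $E_{ij}$. It therefore induces an endomorphism of the root $F$, and is determined by it. All the assertions follow.
\end{proof}

\subsection{Necessity of (\ref{Uineq})}
Let $T$ be irreducible. Fix $x\ne0,1$ and write $\epsilon=\epsilon(x)$. Let $r^\pm$ be the largest part of $\La^\pm(x)$ if $\epsilon=1$, and the number of parts if $\epsilon=-1$.

There is a unit vector $\mu\in\cM$ with $x_s\mu=x\mu$ for $s\le r^+$ and $y_t\mu=x\mu$ for $t\le r^-$, on which the transpositions of $S(r^+)\times S(r^-)$ act by $\epsilon$. Put $\xi:=\iota(\bi,\bj)\mu$ with distinct sites. Take fresh sites $k,l$ and a real polynomial $h$ with $h(x)=1$, and put $\eta:=X_{kl}(hv)\xi$. As in (\ref{pos1}), positivity of the symmetrizers, or of the antisymmetrizers, gives
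\begin{equation}\label{pos2}
\Big\langle\Big(1+\epsilon\sum_{s\le r^+}D((k\,i_s))\Big)\Big(1+\epsilon\sum_{t\le r^-}D((l\,j_t))\Big)\eta,\eta\Big\rangle\ge0.
\end{equation}

We compute the terms, using that $X_{lk}(hv^*)$ kills $\cD_0$. Lemma \ref{l:bubble} gives $\|\eta\|^2=\int h^2\,dm$. For $w=(k\,i_s)$, relations (\ref{St}) and Lemma \ref{l:dots} give
\begin{align*}
\langle D(w)\eta,\eta\rangle&=\big\langle[X_{lk}(hv^*),X_{i_sl}(hv)]D(w)\xi,\xi\big\rangle\\
&=-\big\langle X_{i_sk}(h^2vv^*)D(w)\xi,\xi\big\rangle=-x(1-x).
\end{align*}
For $w=(l\,j_t)$ the commutator is $X_{lj_t}(h^2v^*v)$, and the result is again $-x(1-x)$. For the product of the two transpositions the commutator is $[X_{lk}(hv^*),X_{i_sj_t}(hv)]=0$.

Thus (\ref{pos2}) reads
\begin{equation*}
\int h^2\,dm\ge(r^++r^-)\,|x(1-x)|.
\end{equation*}
Since $m$ has compact support, the infimum of the left-hand side over $h$ is $m(\{x\})=|x(1-x)|\,\nu(x)$. This proves (\ref{Uineq}).

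\subsection{Fock representations}\label{ss:Uex}
It remains to realize every triple satisfying (\ref{Uineq}). The models below are Olshanski's \cite{Ol88,Ol90}. For each $x$ in the support of $\La^+$ or $\La^-$ we construct a homogeneous representation $T_x$. In its root all $x_s$ and $y_t$ equal $x$, and the symmetric groups act by $\La^+(x)\otimes\La^-(x)$.

Let $x<1$, $x\ne0$, and $n=\nu(x)$. Take the Fock space with annihilation operators $a_{ic},b_{ic}$, where $i\ge1$ and $1\le c\le n$. They are fermionic if $x>0$ and bosonic if $x<0$. The operators
\begin{equation*}
\psi_{ic}:=\sqrt{1-x}\,a_{ic}+\sqrt{|x|}\,b_{ic}^*
\end{equation*}
satisfy the same canonical relations. The formulas
\begin{equation*}
E_{ij}:=\sum_c\psi_{ic}^*\psi_{jc},\qquad D_{ij}:=\sum_c(a_{ic}^*a_{jc}-b_{jc}^*b_{ic})
\end{equation*}
define unitary representations $L$ and $D$ of $U(\infty)$, since each $U(N)$ involves finitely many modes. Here $D$ is tame and $D(g)L(g')D(g)^{-1}=L(gg'g^{-1})$. So $R(g):=L(g)^{-1}D(g)$ makes $(L,R)$ an admissible representation.

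In the vacuum, $\psi_{ic}^*\psi_{ic}$ has the Bernoulli or the geometric distribution with mean $|x|$. Hence (\ref{char}) holds with $\phi_x(u)=(1+x(u-1))^{\epsilon(x)n}$.

The group $U(n)$ acts on the index $c$ and commutes with $L$ and $R$. Let $\lambda^\circ$ denote $\lambda$ in the bosonic case and the transposed partition in the fermionic case. By the Cauchy identities, the Fock space is
\begin{equation*}
\bigoplus_{\lambda,\mu}S_\lambda V\otimes S_\mu\overline V\otimes S_{\lambda^\circ}\C^n\otimes S_{\mu^\circ}\overline{\C^n}.
\end{equation*}
By (\ref{Uineq}), $U(n)$ has a highest weight with positive part $\La^+(x)^\circ$ and negative part $\La^-(x)^\circ$. Let $T_x$ be the space of highest vectors of this weight.

This weight occurs in a summand only if $|\lambda|-|\La^+(x)|=|\mu|-|\La^-(x)|\ge0$. When the difference is zero, it occurs only for $\lambda=\La^+(x)$, $\mu=\La^-(x)$, and then exactly once. So $T_x$ is homogeneous and its root carries the required partitions. For $i\ne j$, the part of $E_{ij}$ that preserves the number of particles is $(1-x)A_{ij}-xB_{ji}$. By Lemma \ref{l:dots}, all $x_s$ and $y_t$ equal $x$.

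For $x=0$ take $L=S_{\La^+(0)}V$ and $R=S_{\La^-(0)}\overline V$, acting on the two factors of their tensor product. Here $\phi_0=1$.

Interchanging $L$ and $R$ replaces $\pi$ by $1-\pi$, $z$ by $1-z$, and $\phi(u)$ by $\phi(u^{-1})$. For $x\ge1$ we apply this to the model built at the point $1-x$ from the partitions $\La^\pm(x)$, with $n=\nu(x)$ if $x>1$. This gives $T_x$ and its function $\phi_x$.

The quotient $\phi/\prod_x\phi_x$ is again of the form (\ref{phi}). Take the tensor product of the corresponding spherical representation with all the $T_x$. It is homogeneous with function $\phi$. The operators $A_{ij},B_{ij},E_{ij}$ add up under tensor products, so its root is induced from the roots of the $T_x$. This is the irreducible root labelled by $(\La^+,\La^-)$. By Proposition \ref{p:Uroot}, it generates an irreducible representation with the given triple.

Since $\phi$ and the root are invariants of a representation, different triples give inequivalent representations. Theorem \ref{t:U} is proved.

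\end{document}
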